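\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kum}{Kum}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Xbar}{\overline X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fa}{\mathfrak a}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
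\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Boundedness of Brauer groups and Picard lattices]{Boundedness of Brauer groups and Picard lattices\\ of K3 surfaces with few irregular primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Conjectures of Shafarevich and V\'arilly-Alvarado predict that the Picard discriminant and the Brauer group modulo constants of a K3 surface over a number field are bounded in terms of the degree of the field. We prove such bounds for polarized K3 surfaces of any fixed degree and any Picard rank, allowing dependence on one more invariant: the number of primes at which the reduction is bad or acquires a new divisor class of bounded square. The bounds are unconditional and cover torsion at all primes at once. They do not depend on the height of the surface or on the size of the primes being counted.

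The main ingredient is a Diophantine inequality: a point of bounded degree on an orthogonal Shimura variety, with a large Brauer group or a large discriminant and no short Hodge classes, cannot be very close to a given Noether--Lefschetz divisor at any place. We also obtain uniform boundedness for the integral fibers of one-parameter families, and cases of the uniformity problems of Serre and Frey--Mazur.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Two uniformity conjectures}
Two finite invariants control much of the arithmetic of a K3 surface $X$ over a number field $K$. One is the discriminant of the geometric Picard lattice $\Pic(\Xbar)$. The other is the quotient $\Br(X)/\Br_0(X)$ of the Brauer group by the constant classes, which is finite by \cite{SZ08}. Both are expected to satisfy an analogue of Merel's theorem on torsion of elliptic curves.

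\begin{conjecture}[Shafarevich \cite{Sha96}, V\'arilly-Alvarado \cite{VA17}; see {\cite[\S1.4]{BBV}}]\label{conj}
The integers $|\disc\Pic(\Xbar)|$ and $\#\Br(X)/\Br_0(X)$ are bounded in terms of $[K:\Q]$.
\end{conjecture}

The principal results toward this conjecture are the following.
\begin{enumerate}
\item It holds for surfaces with complex multiplication \cite{OS18}. In general it follows from Coleman's conjecture on endomorphism rings \cite{OSZ21}.
\item For a fixed prime $\ell$, the $\ell$-primary part of the Brauer group is bounded in one-parameter families. This is due to Cadoret and Charles \cite{CC20}, after a special case in \cite{VAV17}. Bragg, Brakkee and V\'arilly-Alvarado \cite{BBV} give a second proof in Picard rank $19$, based on moduli of twisted K3 surfaces.
\item Polarized K3 surfaces of a given degree over a fixed field, with good reduction outside a fixed set of primes, are finite in number \cite{And96}. Isogeny estimates bound both invariants by a power of the height (see Lemma~\ref{lem:MW}).
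\end{enumerate}
We want bounds that are independent of the height and hold at all primes, in every Picard rank, over varying fields.

\subsection{Irregular primes}
A polarized K3 surface $(X,H)$ will mean a K3 surface with a Galois-invariant primitive ample class.

\begin{definition}
Let $(X,H)$ be a polarized K3 surface over $K\subset\Qbar$. A prime number $q$ is \emph{$m$-regular} for $(X,H)$ if, for every embedding $\Qbar\to\C_q$, the pair extends to a polarized K3 surface over $\mathcal O_{\C_q}$, and every divisor class $\xi$ on the special fiber with $\xi.H=0$ and $\xi^2\ge -m$ is the specialization of a class on $\Xbar$. We write $s_m(X,H)$ for the number of primes that are not $m$-regular.
\end{definition}

This number is finite, because the classes $\xi$ form a finite scheme over the base of any polarized family. It counts the primes at which the moduli point of $X$ leaves the moduli space or meets a new branch of one fixed Noether--Lefschetz divisor.

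\begin{theorem}\label{thm:main}
There is an absolute constant $m_0$ with the following property. For all positive integers $d,e,s$ there is a constant $B:=B(d,e,s)$ such that every polarized K3 surface $(X,H)$ of degree $2e$ over a number field $K$, with $[K:\Q]\le d$ and $s_{m_0e^2}(X,H)\le s$, satisfies
\begin{equation}\label{eq:bounds}
|\disc\Pic(\Xbar)|\le B,\qquad \#\Br(\Xbar)^{\Gal_K}\le B,\qquad \#\frac{\Br(X)}{\Br_0(X)}\le B.
\end{equation}
In particular, these surfaces have only finitely many geometric Picard lattices.
\end{theorem}

For suitable $d$ and $s$, the surfaces in the theorem are Zariski dense in the $19$-dimensional moduli space. To see this, map the moduli space generically finitely to affine space, and use Brun's sieve to find integral points at which a fixed polynomial has few prime factors.

\begin{remark}
We do not prove Conjecture~\ref{conj}. Our method needs the bound on $s$, and we obtain no explicit value for $B$. Note, however, that the elementary argument bounding torsion of abelian varieties by the number of bad primes has no analogue here. In odd Picard rank, the rank jumps at every good prime, so reduction at a small good prime need not constrain the Brauer group at all.
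\end{remark}

\subsection{One-parameter families}
Over a curve, a single Noether--Lefschetz point suffices, and no condition on the reduction of the surface is needed. Call an algebraic number \emph{$s$-integral} if it is integral outside some set of at most $s$ rational primes.

\begin{theorem}\label{thm:pencil}
Let $\cX\to C$ be a family of quasi-polarized K3 surfaces over a smooth geometrically connected curve over a number field $k$. Let $\varphi$ be a nonconstant rational function on the smooth compactification of $C$. Assume that every pole of $\varphi$ is a point of $C$ at which the geometric Picard rank exceeds the generic one. Then for all $d,s$ there is a constant $B$ such that \eqref{eq:bounds} holds for $X=\cX_c$ whenever $c\in C(K)$, $[K:k]\le d$, and $\varphi(c)$ is $s$-integral.
\end{theorem}

\begin{example}
Let $F,G$ be quartic forms in four variables over $k$. Suppose that $F=0$ is smooth and that $G=0$ is singular with only rational double points. Then the smooth quartics $F+tG=0$ have uniformly bounded Brauer groups modulo constants, as $t$ ranges over the algebraic integers of bounded degree. Indeed, after a finite base change the pencil has a simultaneous resolution above $t=\infty$, and the exceptional curves raise the Picard rank there. The generic Picard rank is arbitrary.
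\end{example}

\begin{corollary}\label{cor:elliptic}
Fix an elliptic curve $E_0$ over a number field $k$ and integers $d,s$. There is a constant $B$ with the following property. Let $E$ be an elliptic curve over an extension $K/k$ of degree at most $d$ such that $1/(j(E)-j(E_0))$ is $s$-integral, and let $p>B$ be prime.
\begin{enumerate}
\item If $E_0$ has complex multiplication and $E$ does not, then the Galois image on $E[p]$ is not contained in the normalizer of a Cartan subgroup.
\item If $E[p]\simeq E_0[p]$ as $\Gal_K$-modules, then $E$ and $E_0$ are geometrically isogenous.
\end{enumerate}
\end{corollary}

Turcas \cite{Tur26} deduces Serre uniformity from the Bombieri--Lang conjecture. He also reports an announcement by Alp\"oge, so far without proofs, of both statements. This would make the integrality hypothesis in (1) unnecessary. Nothing below depends on that announcement.

\subsection{The method}
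Both theorems rest on Theorem~\ref{thm:local}. It concerns points of bounded degree with no short Hodge classes. If their Brauer groups or discriminants tend to infinity, then their distance to a fixed Noether--Lefschetz divisor is at least $\exp(-o(h))$ at every place, where $h$ is the height.

To prove this, we enlarge the lattice and use the Brauer class or the large discriminant to construct a Galois-stable Kneser neighbor. The neighbor has many Hodge classes, all of them long, and it is still close to a Noether--Lefschetz divisor. Such neighbors are Zariski dense in a component of one fixed Shimura variety, and they lift to one fixed cover without enlarging their fields. On that cover Runge's method gives a contradiction.

For Theorem~\ref{thm:main} we must also show that the irregular places force closeness to such a divisor, and not merely to the boundary. We do this by multiplying together Hecke translates of a Borcherds product.

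Several ideas come from earlier work. Bilu and Parent \cite{BP11} combined Runge's method with isogeny estimates at the cusps of modular curves. Levin \cite{Lev08} and Le Fourn \cite{LF19} developed Runge's method in higher dimension, the latter on Siegel varieties of fixed level. Gluing along Galois-stable torsion goes back to Masser and W\"ustholz, and Turcas \cite{Tur26} uses it to reach a fixed Siegel threefold. Our density argument follows Edixhoven and Yafaev \cite{EY03}, and our count of modular forms follows \cite{GHS08}. Local and global intersections with special divisors are compared, for a fixed point and varying divisors, in \cite{SSTT22,Tay25}. Points that are $v$-adically close to special points also occur in the G-function method; see for instance \cite{Pap25}.

\subsection{Notation}
From now on we change the sign of the intersection form, so that period lattices have signature $(b,2)$. For a positive definite lattice $N$, $\min N$ is the least square of a nonzero vector, and $\min 0=\infty$. We fix $\Qbar\subset\C$. A \emph{place} is an embedding $\iota\colon\Qbar\to\C_q$, where $q$ is a prime or $\infty$ and $\C_q$ has its standard absolute value. Implied constants never depend on the place or on the varying point.

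\section{Orthogonal Shimura Varieties, Heights, and Discs}

\subsection{Shimura varieties}
We use the standard theory as presented in \cite[\S\S3--5]{MP15} and \cite[\S4]{AGHM18}. Let $\Lambda$ be a lattice of signature $(b,2)$ with $b\ge1$. For $3\mid n$, let $S(\Lambda,n)$ be the Shimura variety of $\SO(\Lambda_\Q)$ whose level is the subgroup of $\SO(\Lambda\otimes\widehat\Z)$ acting trivially on $\Lambda^\vee/n\Lambda$. It is smooth and quasi-projective over $\Q$. Put $S(\Lambda):=S(\Lambda,3)$. A primitive embedding $\Lambda\subset\Lambda'$ of such lattices induces a finite unramified morphism $S(\Lambda,n)\to S(\Lambda',n)$, along which $\Lambda^\perp$ is a constant system of Hodge classes.

A complex point $x$ carries a lattice $\Lambda_x$ in the genus of $\Lambda$, with a Hodge structure of weight $0$ and $h^{1,-1}=1$. The $(1,-1)$-parts form a line bundle $\omega$. Write $N_x\subset\Lambda_x$ for the lattice of Hodge classes, which is positive definite, and put $T_x:=N_x^\perp$.

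The groups $\Lambda_x\otimes\widehat\Z$ are the stalks of a lisse sheaf defined over $\Q$. Hodge classes are endomorphisms of the Kuga--Satake abelian variety $A_x$. They therefore make sense over $\C_q$ and are preserved by field automorphisms. The points having a Hodge class $r$ with $0<r^2\le m$ form a divisor $Z(m)$ defined over $\Q$.

If $x$ is defined over a number field $K$, then $\Gal_K$ acts on $N_x$ through a finite group, of bounded order by Minkowski's theorem. We set
\[
\beta(x/K):=|\disc T_x|\cdot\bigl(\text{exponent of }(T_x\otimes\Q/\Z)^{\Gal_K}\bigr).
\]
This does not decrease when $K$ is enlarged.

\subsection{Heights}
The bundle $\omega$ extends to an ample $\Q$-line bundle on the Baily--Borel compactification. At finite places we give it the norms coming from an integral model, and at infinite places the Petersson norm. Let $h$ be the resulting height, normalized so that $h\ge1$. For a modular form $F$ of weight $k$ over $K$ with $F(x)\ne0$,
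\begin{equation}\label{eq:height}
k\,h(x)=\frac1{[K:\Q]}\sum_q\ \sum_{\iota\colon K\to\C_q}-\log\|F(x)\|_\iota .
\end{equation}
A continuous metric on the compactification, used in place of the Petersson norm, gives a Weil height $h^*=h+O(\log 2h)$.

The norm of a cusp form is bounded at every place, and is at most $1$ above almost all primes. The morphisms above extend to the compactifications. Hence they preserve norms up to bounded factors, equal to $1$ above almost all primes.

A nonzero vector of $\omega_x$ induces an isomorphism $\mathrm H^1(A_x,\mathcal O)\to \mathrm H^0(A_x,\Omega^1)$. Its determinant identifies a power of $\omega$ with the product of the Hodge line bundles of $A_x$ and its dual. By \cite[V.2, V.4]{FC90}, our norms agree with the Faltings norms in the sense just described. In particular $h$ is a positive multiple of the stable Faltings height of $A_x$, up to $O(1)$.

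\begin{lemma}\label{lem:MW}
There is $C=C(\Lambda,d)$ such that $\beta(x/K)\le C\,h(x)^C$ for all $x\in S(\Lambda)(K)$ with $[K:\Q]\le d$.
\end{lemma}

\begin{proof}
After an extension of bounded degree, $A=A_x$ and its endomorphisms are defined over $K$, and $A$ has a polarization of bounded degree. Masser and W\"ustholz bound two quantities by a constant times a power of $h(x)$. The first is the discriminant of $\End(A)$ for the Rosati form \cite{MW94}. The second is a positive integer $c_1$ that kills the cokernel of $\End(A)\to\End_{\Gal_K}(A[n])$ for every $n$ \cite{MW95}.

The representation $\Lambda_\Q$ is a direct summand of $\End(\mathrm H_1(A,\Q))$. So there is a map $\pi\colon\End(\mathrm H_1(A,\Z))\to\Lambda_x$ whose restriction to $\Lambda_x$ is multiplication by a fixed integer $c_2\neq0$. It respects Hodge structures and Galois actions, and by homogeneity it has bounded norm for the Hodge metrics. Thus $\pi(\End A)$ has finite index in $N_x$ and is generated by vectors of polynomially bounded length. This bounds $\disc N_x$, and hence $\disc T_x$.

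Suppose that $a\in T_x$ and that $a/n$ is Galois invariant modulo $T_x$. Then $c_1c_2a\in N_x+n\Lambda_x$. Projecting orthogonally gives $c_1c_2a/n\in T_x^\vee$, so $c_1c_2\disc T_x$ kills the class of $a/n$.
\end{proof}

\subsection{Neighbors}
Suppose that $\Lambda$ is unimodular. An \emph{$n$-neighbor} of $x\in S(\Lambda)(\Qbar)$ is a lattice $\Lambda'\simeq\Lambda$ with $n\Lambda_x\subset\Lambda'\subset n^{-1}\Lambda_x$. With a level structure, it defines a point $x'\in S(\Lambda)(\Qbar)$. This point is the image of a lift of $x$ under a Hecke translation $S(\Lambda,3n^2)\to S(\Lambda)$. That morphism is defined over $\Q$, and it identifies the rational Hodge structures and the bundles $\omega$. If $x$ is defined over $K$ and $\Lambda'\otimes\widehat\Z$ is Galois stable, then $x'$ is defined over the extension of $K$ that trivializes $\Lambda'/3\Lambda'$.

Hecke translations preserve the Petersson norm. The translating element lifts to $\mathrm{GSpin}$, and the lift can be scaled so that it and its inverse have denominators dividing $(2n)^{C}$ in the Clifford algebra, with $C=C(\Lambda)$. We obtain a quasi-isogeny $\psi$ from $A_x$ to $A_{x'}$ such that $(2n)^C\psi^{\pm1}$ are isogenies. Comparing Faltings norms, we find that
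\begin{equation}\label{eq:isogeny}
\text{the translation changes $h$, and $\log\|\cdot\|_\iota$ at each place, by $O(\log 2n)$.}
\end{equation}

The basic example is due to Kneser. Let $p>3$ be prime and let $\fl\subset\Lambda_x/p$ be an isotropic line. Choose $u\in\Lambda_x$ generating $\fl$ with $p^2\mid u^2$, and put
\[
\Lambda_\fl:=\{y\in\Lambda_x: y.u\equiv0 \bmod p\}+\Z\,u/p .
\]
This $p$-neighbor depends only on $\fl$, and it inherits the level structure of $x$. We will often use the following observation:
\begin{equation}\label{eq:kneser}
\text{if $y\in\Lambda_\fl$, then either $y\in\Lambda_x$ and $y\perp\fl$, or $py\in\Lambda_x$ generates $\fl$.}
\end{equation}

\subsection{Discs}
The next definition measures closeness to $Z(m)$ in the same way at all places, including those of bad reduction.

\begin{definition}
Let $\Lambda$ be arbitrary, let $x\in S(\Lambda)(\Qbar)$, and let $\iota\colon\Qbar\to\C_q$ be a place. An \emph{$m$-disc} through $x$ at $\iota$ consists of
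\begin{itemize}
\item an analytic map $\phi$ from the open unit disc over $\C_q$ to $S(\Lambda)$, and a point $a$ with $\phi(a)=\iota(x)$;
\item a Hodge class $r$ at $\phi(0)$ with $0<r^2\le m$;
\item a nowhere vanishing section $\sigma$ of $\phi^*\omega$ with $A:=\sup\bigl|\log\|\sigma\|\bigr|<\infty$.
\end{itemize}
Its \emph{depth} is $-\log|a|-A$. We write $t_m(x)$ for the supremum of $0$ and the depths of all $m$-discs through $x$, at all places.
\end{definition}

We use a theorem of Dwork and Robba \cite[Theorem~3.1]{DR79} in the following form: a finite \'etale cover of degree $n$ of the open unit disc over $\C_q$ splits over the open subdisc of radius $n^{-2}$. For $q=\infty$ this is clear.

\begin{lemma}\label{lem:transport}
Let $\Lambda$ be unimodular. There is $C=C(\Lambda)$ with the following property. Given an $m$-disc through $x$ of depth $t>C\log2n$, parallel transport of $r$ defines a class $\bar r\in\Lambda_x/n\Lambda_x$. If an $n$-neighbor contains the coset $\bar r$, then the corresponding point $x'$ lies on an $m$-disc of depth at least $t-C\log 2n$.
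\end{lemma}

\begin{proof}
The degree of $S(\Lambda,3n^2)\to S(\Lambda)$ is polynomially bounded in $n$. Shrink and rescale the disc so that this cover splits; the depth drops by $O(\log2n)$. The sheaf with stalks $\Lambda_x/3n^2\Lambda_x$ is now constant on the disc, which defines $\bar r$. Lift the disc and apply the Hecke translation. The new lattice at the center contains $r$, because this is a condition modulo $n$. By \eqref{eq:isogeny}, $A$ changes by $O(\log 2n)$.
\end{proof}

\section{Runge's Method at a Fixed Level}

Let $\Lambda_0$ be a unimodular lattice of signature $(b,2)$ whose rank is a prime $\ge7$, and put $S=S(\Lambda_0)$. Fix $d,m\ge1$ and $\delta>0$. For $B\geq1$, let $\cP_B$ be the set of points $x\in S(K)$, with $K$ ranging over fields of degree at most $d$, such that
\[
\Gal_K\text{ acts trivially on }N_x,\qquad \rk N_x\ge4,\qquad \min N_x>B,\qquad t_m(x)>\delta h(x)+B .
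\]

\begin{proposition}\label{prop:runge}
The set $\cP_B$ is empty for large $B$.
\end{proposition}

\subsection{Zariski density}

\begin{lemma}\label{lem:dense}
If every $\cP_B$ is nonempty, then there is a geometric component of $S$ in which every $\cP_B$ is Zariski dense.
\end{lemma}

\begin{proof}
The Zariski closures of the sets $\cP_B$ decrease with $B$, so they stabilize at a nonempty closed set $Y$. Let $Y_1$ be an irreducible component of $Y$. Each $\cP_B\cap Y_1$ is dense in $Y_1$, so $Y_1$ is contained in no $Z(B)$. A very general point of $Y_1$ therefore has no nonzero Hodge class. Points of $\cP_B$ do have Hodge classes, so $\dim Y_1>0$.

The generic Hodge structure on $Y_1$ is irreducible. By Zarhin \cite{Zar83}, its endomorphism algebra is a CM field, or a totally real field over which the Hodge structure has dimension greater than one. As the rank is an odd prime, this field is $\Q$, and by the same work the Mumford--Tate group is the full special orthogonal group. The connected algebraic monodromy group of the smooth locus of $Y_1$ is nontrivial and normal in it \cite{And92}, so the monodromy is Zariski dense. By strong approximation \cite{Wei84}, its image modulo a large prime $p$ contains the commutator subgroup of $\SO(\Lambda_0/p)$, which is transitive on isotropic lines. Fix $p>3$ that works for all components of $Y$. Then the variety $Y_1'$ of pairs $(x,\fl)$, with $x\in Y_1$ and $\fl\subset\Lambda_{0,x}/p$ an isotropic line, is irreducible.

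Take $B$ so large that $\cP_B\subset Y$, and let $x\in\cP_{B'}\cap Y_1$ with $B'$ much larger than $B$. Choose a disc through $x$ of depth greater than $\delta h(x)+B'$, and let $\bar r$ be its class modulo $p$. The subspace of $N_x/p$ orthogonal to $\bar r$ has dimension at least $3$, so it contains an isotropic line $\fl$. This line is Galois invariant, so the neighbor $x'$ is defined over the same field as $x$. We have $N_{x'}\otimes\Q=N_x\otimes\Q$ and $\min N_{x'}>B'/p^2$. Lemma~\ref{lem:transport} and \eqref{eq:isogeny} now give $x'\in\cP_B$.

The pairs $(x,\fl)$ just constructed lie over a dense subset of $Y_1$, so they are dense in $Y_1'$. Hence all Kneser $p$-neighbors of all points of $Y$ lie in $Y$.

Any two self-dual lattices in $\Lambda_0\otimes\Q_p$ are joined by a chain of such neighbors. So, on a component of $S$ meeting $Y$, the preimage of $Y$ in the period domain is stable under a congruence subgroup of $\mathrm{Spin}(\Lambda_0[1/p])$. This subgroup is dense in $\mathrm{Spin}(\Lambda_0\otimes\R)$ by strong approximation. Thus $Y$ contains the component.
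\end{proof}

\subsection{Modular forms with high vanishing}
For a prime $\ell>\max(3,m)$, let $S'\to S$ be the finite \'etale cover of pairs $(x,u)$, where $u\in\Lambda_{0,x}/\ell$ is a nonzero isotropic vector. For $c\in\F_\ell$, let $Z_c\subset S'$ be the divisor of pairs for which $r.u=c$ for some $r\in N_x$ with $0<r^2\le m$. Both $S'$ and $Z_c$ are defined over $\Q$.

\begin{lemma}\label{lem:forms}
Let $\theta$ be a positive integer. If $\ell$ is large, then for each $c$ there is a cusp form $F_c$ on $S'$, of some weight $k>0$ and defined over $\Q$, that is nonzero on every geometric component and vanishes to order at least $\theta k$ along $Z_c$.
\end{lemma}

\begin{proof}
The cusp forms of weight $k$ with this vanishing form a vector space defined over $\Q$. It therefore suffices to find a nonzero one on each complex component, for all large $k$.

Let $\Gamma\backslash\cD$ be a component of $S$. By strong approximation, $\Gamma$ is transitive on the $n:=\ell^{b+1}-1$ nonzero isotropic vectors modulo $\ell$. So the preimage of this component is $\Gamma'\backslash\cD$, where $\Gamma'$ is the stabilizer of one vector $u$. By Hirzebruch--Mumford proportionality \cite{Mum77}, the space of cusp forms of weight $k$ for $\Gamma'$ has dimension $(c_1n+o(1))k^b$, with $c_1>0$ independent of $\ell$.

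There are finitely many $\Gamma$-orbits of vectors $r$ with $0<r^2\le m$. Each such $r$ is nonzero modulo $\ell$, so at most $2\ell^b$ isotropic vectors pair with it to give $c$. Let $\cD_r\subset\cD$ be the divisor orthogonal to $r$, and $\Gamma'_r$ the stabilizer of $r$. It follows that the quotients $\Gamma_r'\backslash\cD_r$, taken over the $\Gamma'$-orbits of those $r$ with $r.u=c$, have total volume $O(n/\ell)$.

If a form $F(z)$ of weight $k$ vanishes to order $j$ along $\cD_r$, then $F(z)/(r.z)^j$ restricts to a modular form of weight $k+j$ for $\Gamma'_r$. Applying proportionality in dimension $b-1$ for each $j<\theta k$, we see that the required vanishing imposes at most
\[
\bigl(c_2(1+\theta)^b\,n/\ell+o(1)\bigr)k^b
\]
linear conditions, with $c_2$ independent of $\ell$. Take $\ell>c_2(1+\theta)^b/c_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:runge}]
Choose $\theta\ge\max(2,d/\delta)$, and then $\ell$ and the forms $F_c$ as in Lemma~\ref{lem:forms}. Suppose that no $\cP_B$ is empty. By Lemma~\ref{lem:dense}, for every $B$ there is $x\in\cP_B$ above which none of the $F_c$ vanishes. Choose a nonzero isotropic vector $u\in N_x/\ell$. It is Galois invariant, so $(x,u)\in S'$ has degree at most $d$.

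For large $B$, a disc through $x$ can be shrunk and lifted to a disc through $(x,u)$ of depth $t\ge\delta h(x)+B-O(1)$, at some place $\iota$. Its center lies on some $Z_c$. Write $\phi^*F_c=g\sigma^k$. The function $g$ vanishes to order at least $\theta k$ at $0$, and $|g|\ll \exp(kA)$ since $F_c$ has bounded norm. The Schwarz lemma gives
\[
\|F_c(x,u)\|_\iota\ll \exp(2kA)\,|a|^{\theta k}\le \exp(-\theta kt).
\]
In \eqref{eq:height} this place has weight at least $1/d$, and the sum of the other terms is bounded below. Hence
\[
h(x)\ge \frac\theta d\,\bigl(\delta h(x)+B\bigr)-O(1)\ge h(x)+\frac{\theta B}{d}-O(1).
\]
This is false for large $B$.
\end{proof}

\subsection{The local inequality}

\begin{theorem}\label{thm:local}
Let $\Lambda$ be an even lattice of signature $(b,2)$ with $b\ge1$. Let $x_i\in S(\Lambda)(K_i)$ be points over number fields of bounded degree such that $\min N_{x_i}\to\infty$ and $\beta(x_i/K_i)\to\infty$. Then $h(x_i)\to\infty$, and $t_m(x_i)=o(h(x_i))$ for every $m$.
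\end{theorem}

\begin{proof}
After extensions of bounded degree, Galois acts trivially on $N_{x_i}$. Lemma~\ref{lem:MW} gives $h(x_i)\to\infty$ and $\log\beta(x_i/K_i)=o(h(x_i))$. Suppose that, along a subsequence, $x_i$ lies on an $m$-disc of depth at least $2\delta h(x_i)$, where $\delta>0$.

Embed $\Lambda$ primitively in a unimodular lattice $\Lambda_2$ with positive definite complement \cite{Nik79}. Put $\Lambda_0=\Lambda_2\oplus\Z^\kappa$, where $\kappa\ge7$ is chosen so that the rank is prime. Let $o_1$ be the first standard basis vector of $\Z^\kappa$.

Map the points and the discs to $S(\Lambda_0)$. The vector $o_1$ is a constant Hodge class along each disc. So each disc is an $(m+1)$-disc both for its class $r$ and for the class $r+o_1$. Parallel transport carries these to $\bar r$ and $\bar r+o_1$, with $\bar r$ represented by a vector of $\Lambda_{x_i}$.

Fix $B$. For large $i$, Proposition~\ref{prop:lattice} gives a Galois-stable $n_i$-neighbor, with $n_i\le2\beta(x_i/K_i)$, that contains one of these two cosets and whose Hodge lattice has minimum greater than $B$. The corresponding point $x_i'$ is defined over a field of degree at most a constant $d$ independent of $B$. Its Hodge lattice has rank at least $\kappa$ and trivial Galois action. Since $\log n_i=o(h(x_i))$, Lemma~\ref{lem:transport} and \eqref{eq:isogeny} give
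\[
t_{m+1}(x_i')\ge(2\delta-o(1))\,h(x_i'),\qquad h(x_i')\to\infty .
\]
So $\cP_B$, formed with the parameters $(d,m+1,\delta)$, is nonempty for every $B$. This contradicts Proposition~\ref{prop:runge}.
\end{proof}

\section{Borcherds Products near the Boundary}

Let $\Lambda_1=E_8^{\oplus3}\oplus U^{\oplus2}$. Borcherds \cite{Bor95} constructed a modular form $\Phi$ of weight $12$ whose zeros on $S(\Lambda_1)$ are exactly the points with a Hodge class of square $2$. Its divisor is defined over $\Qbar$, so after scaling on each component $\Phi$ is too.

Let $p>3$ be prime. Each isotropic line $\fl\subset\Lambda_1/p$ defines a neighbor map $S(\Lambda_1,3p)\to S(\Lambda_1)$, and we write $\Phi_\fl$ for the pullback of $\Phi$. There are between $p^{26}$ and $2p^{26}$ such lines. We show that a product of many $\Phi_\fl$ vanishes very little at the boundary in comparison with its weight.

\subsection{Orders of vanishing at cusps}
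Let $\Lambda\subset\Lambda_1$ be a primitive sublattice of signature $(b,2)$ with $b\geq1$, and let $Y$ be a geometric component of $S(\Lambda,3p)$. We may assume that $Y$ is a quotient of the period domain of $\Lambda$ itself.

A primitive isotropic vector $\epsilon\in\Lambda$ presents this domain as a tube over a cone of negative vectors in $(\epsilon^\perp\cap\Lambda_\R)/\R\epsilon$. For $v$ in this open cone and a nonzero modular form $G$ on $Y$, put
\[
\nu_{\epsilon,v}(G):=\min\{|\lambda.v| : \lambda\text{ occurs in the Fourier expansion of $G$ at }\epsilon\}.
\]
Equivalently, $\log|G(z+itv)|=-2\pi t\,\nu_{\epsilon,v}(G)+o(t)$ as $t\to\infty$, for general $z$ in the tube. Thus $\nu_{\epsilon,v}$ depends only on the nilpotent element $\epsilon\wedge v$ of the Lie algebra.

\begin{proposition}\label{prop:contraction}
There is an absolute constant $C_0$ with the following property. Let $f$ be a cusp form on $S(\Lambda_1)$ that is not identically zero on $Y$, and let $\cL$ be a set of lines $\fl$ such that $\Phi_\fl$ is not identically zero on $Y$. Then, for all $\epsilon$ and $v$,
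\[
\sum_{\fl\in\cL}\nu_{\epsilon,v}(\Phi_\fl)\le C_0\,p^{51/2}\,\nu_{\epsilon,v}(f).
\]
\end{proposition}

\begin{proof}
All implied constants in this proof are absolute. Let $M=(\epsilon^\perp\cap\Lambda_1)/\Z\epsilon$, the even unimodular lattice of signature $(25,1)$. Let $\cC\subset M_\R$ be the open cone of negative vectors containing $v$, and put
\[
\mu_M(v):=\min\{|w.v|: w\in M\cap\cC\}.
\]
The Fourier expansion of $f$ on $S(\Lambda_1)$ is supported on $\frac13M\cap\cC$. Hence $\nu_{\epsilon,v}(f)\ge\mu_M(v)/3$.

By reduction theory \cite[Chapter~II]{AMRT}, we may identify $M$ with a fixed model so that $v$ lies in one of finitely many rational polyhedral cones. Write $v=\sum t_jv_j$, where $t_j\ge0$ and the $v_j$ are fixed nonzero vectors of $M\cap\overline\cC$. Each $w\in M\cap\cC$ satisfies $w.v_j\le-1$. So for a fixed Euclidean norm we have $|v|\ll\mu_M(v)$.

We first treat $\Phi$ itself. Near the cusp it is given by a product \cite[Theorem~13.3]{Bor98}
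\[
\Phi(z)=\text{const}\cdot\mathbf e(\rho.z)\prod_{\lambda>0}\bigl(1-\mathbf e(\lambda.z)\bigr)^{c(\lambda)},\qquad \mathbf e(\tau):=\exp(2\pi i\tau),
\]
where we use a Weyl chamber whose closure contains $v$, and $\rho$ is its Weyl vector. Along the ray $z+itv$, the finitely many factors with $\lambda.v=0$ are constant, and the product of the others tends to $1$. So $\Phi$ either vanishes on the ray or decays at the rate $|\rho.v|$, independently of $z$.

Consequently, if $\Phi$ is not identically zero on $Y$, its order on $Y$ equals its order on $S(\Lambda_1)$. The latter is at most $|\lambda_0.v|$ for any fixed Fourier index $\lambda_0$ of $\Phi$. This proves
\begin{equation}\label{eq:weyl}
\nu_{\epsilon,v}(\Phi)\ll\mu_M(v).
\end{equation}

We apply \eqref{eq:weyl} to each neighbor $\Lambda_{1,\fl}$. Let $\epsilon_\fl$ be its primitive vector on the ray through $\epsilon$, and let $M_\fl\subset M_\Q$ be its analogue of $M$. There are three cases.

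\emph{Case 1: $\fl\not\perp\epsilon$.} Then $\epsilon_\fl=p\epsilon$. Any vector of $\epsilon^\perp\cap\Lambda_1$ can be made orthogonal to $\fl$ by adding a multiple of $\epsilon$. So $M_\fl\supset M$, and equality holds by unimodularity. As $\epsilon\wedge v=\epsilon_\fl\wedge(v/p)$, we get $\nu_{\epsilon,v}(\Phi_\fl)\ll\mu_M(v)/p$. These lines contribute $O(p^{25}\mu_M(v))$.

\emph{Case 2: $\epsilon$ generates $\fl$.} Then $\epsilon_\fl=\epsilon/p$ and $M_\fl=M$. This line contributes $O(p\,\mu_M(v))$.

\emph{Case 3: $\fl\perp\epsilon$, and $\fl$ maps onto a line $\bar\fl\subset M/p$.} There are $O(p^{25})$ such lines, and $p$ of them above each $\bar\fl$. Here $\epsilon_\fl=\epsilon$, and $M_\fl$ contains $M':=\{w\in M:w\perp\bar\fl\}$. So $\nu_{\epsilon,v}(\Phi_\fl)\ll|w|\,\mu_M(v)$ for every $w\in M'\cap\cC$, and we can always take $|w|\ll p$.

The lattice $pM'^\vee$ consists of the vectors of $M$ that reduce into $\bar\fl$. Apart from $O(p^{13})$ lines $\bar\fl$, it has no nonzero vector of length at most $\sqrt p$. By the transference theorem, $M'$ then has covering radius $O(\sqrt p)$, and we can take $|w|\ll\sqrt p$. This case contributes $O\bigl((p^{51/2}+p^{15})\mu_M(v)\bigr)$.
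\end{proof}

\subsection{From small values to discs}
For a modular form $G$ over $\Qbar$, put $\lambda_G(y,\iota):=-\log\|G(y)\|_\iota$, using the metrics that define $h^*$. For $y\in Y(\Qbar)$, the number $t_m(y)$ refers to the image of $y$ in $S(\Lambda)$.

\begin{lemma}\label{lem:discs}
Let $\Psi$ and $f$ be nonzero modular forms on $Y$ over $\Qbar$, and suppose that the zeros of $\Psi$ lie in $Z(m)$. Let $\eta$ be a positive integer such that $\nu_{\epsilon,v}(\Psi)\le\eta\,\nu_{\epsilon,v}(f)$ for all $\epsilon,v$. Then there is an integer $J$ such that
\[
\lambda_\Psi(y,\iota)\le\eta\,\lambda_f(y,\iota)+J\,t_m(y)+O(\log 2h(y))
\]
for all places $\iota$ and all points $y$ of bounded degree with $\Psi(y)f(y)\ne0$.
\end{lemma}

\begin{proof}
Choose a smooth projective toroidal compactification $\overline Y$ over a number field, with simple normal crossings boundary. In local trivializations of the canonical extension of $\omega$, regard $\Psi$ and $f$ as functions. Let $\fa$ be the ideal sheaf generated by $\Psi$ and its iterated derivatives along logarithmic vector fields. By Noetherianity, the derivatives of order at most some $J$ generate it.

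An ideal stable under all logarithmic vector fields is locally generated by monomials in the boundary coordinates, as one checks in the completed local rings. So the integral closure of $\fa$ is determined by the monomial valuations of $\overline Y$. The valuations attached to the interiors of the maximal cones of the fan are the $\nu_{\epsilon,v}$, and the others are limits of these. For each of them the hypothesis gives $\nu(f^\eta)\ge\nu(\Psi)\ge\nu(\fa)$. Hence $f^\eta$ is integral over $\fa$. At every place, therefore, some logarithmic derivative of $\Psi$ of order at most $J$ has absolute value $\gg|f(y)|^\eta$ at $y$.

Next choose local coordinates $z_j$ near $\iota(y)$ in which the boundary is a union of coordinate hyperplanes. Map the open unit polydisc to $Y$ by
\[
z_j=z_j(y)(1+c\tau_j)\ \text{ for boundary coordinates},\qquad z_j=z_j(y)+c\tau_j\ \text{ otherwise}.
\]
Above almost all primes we use the residue polydiscs of a smooth model and $c=1$. Above each remaining $q$, points of bounded degree lie in a compact set, so finitely many charts and one constant $c\neq0$ suffice.

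The pullback of $\Psi$ to the polydisc is bounded, and it has a Taylor coefficient of order at most $J$ and size $\gg|f(y)|^\eta$. The same holds for its restriction $g(\tau)=\sum g_j\tau^j$ to a suitable line through the origin. Note that $g_0=\Psi(y)$.

Let $\varrho\le1/4$ be maximal such that $g$ has no zero in $|\tau|<\varrho$. At a finite place, $|g_j|\le|g_0|\varrho^{-j}$. At an infinite place, the Borel--Carath\'eodory inequality for $\log(g/g_0)$ gives $|g_j|\ll|g_0|(L/\varrho)^j$ for $j\le J$, where $L=1+\bigl|\log|g_0|\bigr|$. Since $y$ has bounded degree, $L\ll h(y)$. In both cases,
\[
\lambda_\Psi(y,\iota)\le\eta\,\lambda_f(y,\iota)-J\log\varrho+O(\log2h(y)).
\]

It remains to show that $-\log\varrho\le t_m(y)+O(1)$. We may assume that $\varrho<1/8$, so that $g$ has a zero of absolute value $\varrho$. A disc of radius between $1/4$ and $1/2$ about this zero contains the origin, and its center maps into $Z(m)$. It carries a section $\sigma$ with $A=O(1)$. At a finite place we take the local generator of $\omega$. At an infinite place, the Schwarz--Pick lemma shows that the disc lifts into a ball of bounded radius in the period domain, and homogeneity gives the section. After rescaling, we have an $m$-disc of depth $-\log\varrho-O(1)$.
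\end{proof}

\section{Application to K3 Surfaces}

\subsection{Preliminaries}
Fix cusp forms $f_1,\dots,f_n$ on $S(\Lambda_1)$ of a common weight $k_0$, defined over $\Q$ and with no common zero.

Let $x\in S(\Lambda_1,3p)$. By \eqref{eq:kneser}, $\Phi_\fl(x)=0$ only if $\fl$ is orthogonal to a root of $N_x$ or is contained in $N_x/p$. As $N_x$ has rank at most $26$ and boundedly many roots, this happens for $O(p^{25})$ lines. We now fix a prime $p>3$, large enough that the following hold with $\eta:=\lceil C_0p^{51/2}\rceil$:
\begin{equation}\label{eq:p}
\eta k_0\le p^{26},\qquad \#\{\fl:\Phi_\fl(x)\ne0\}\ge p^{26}/2\quad\text{for every }x .
\end{equation}
Put $m_0:=8p^2$.

The primitive cohomology lattice $\Lambda_{2e}$ of a polarized K3 surface of degree $2e$ embeds primitively in $\Lambda_1$. By \cite[\S5]{MP15}, which builds on work of Rizov, a finite \'etale cover $\cM$ of the moduli stack over $\Q$ has a period morphism to $S(\Lambda_{2e},3p)$. This morphism is compatible with the Galois actions on primitive cohomology with $\widehat\Z(1)$-coefficients. The same is true for quasi-polarizations.

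Thus $(X,H)$ over $K$ gives a point $x\in S(\Lambda_1,3p)(K')$, with $[K':K]$ bounded in terms of $e$. The lattice $T_x$ is the transcendental lattice of $X$.

\begin{lemma}\label{lem:beta}
The three quantities in \eqref{eq:bounds} are bounded in terms of $\beta(x/K')$.
\end{lemma}

\begin{proof}
We have $|\disc\Pic(\Xbar)|=|\disc T_x|$. The Kummer sequence gives $\Br(\Xbar)\simeq T_x^\vee\otimes\Q/\Z$. Multiplication by $\disc T_x$ maps this group equivariantly to $T_x\otimes\Q/\Z$, so $\beta(x/K')$ kills its invariants. Hence $\#\Br(\Xbar)^{\Gal_K}\le\beta(x/K')^{21}$. Finally, the kernel of $\Br(X)/\Br_0(X)\to\Br(\Xbar)^{\Gal_K}$ has absolutely bounded order \cite[Proposition~6.3]{VAV17}.
\end{proof}

\begin{lemma}\label{lem:unit}
There is a finite set of primes $\Sigma_0$, depending only on $e$, with the following property. If $q\notin\Sigma_0$ is $m_0e^2$-regular for $(X,H)$ and $\Phi_\fl(x)\ne0$, then $\lambda_{\Phi_\fl}(x,\iota)=0$ for all $\iota$ above $q$.
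\end{lemma}

\begin{proof}
Let $\cH\to\cM$ be the finite morphism parametrizing divisor classes $\xi$ with $\xi.H=0$ and $|\xi^2|\le m_0e^2$, including $\xi=0$. If $r$ is a Hodge root of $\Lambda_{1,\fl}$, then $pr\in\Lambda_1$. The orthogonal projection of $2epr$ to primitive cohomology is therefore an integral Hodge class $\xi$ with $|\xi^2|\le8e^2p^2$. Conversely, a root of $\Lambda_{1,\fl}$ whose projection is a Hodge class is itself a Hodge class.

The condition that $\xi$ arises from a root in this way is locally constant on $\cH(\C)$. So the zero set of $\Phi_\fl$ on $\cM_{\Qbar}$ is the image of an open and closed subspace $\cH_\fl\subset\cH_{\Qbar}$.

Spread out over a ring of integers, inverting a finite set $\Sigma_0$ of primes. We may assume that $\cM$ remains finite \'etale over the moduli stack, that $\cH_\fl$ remains open and closed, and that its image remains the zero set of $\Phi_\fl$. We may also assume that the integral structure on $\omega$ induces our norms.

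Since $q$ is regular, $\iota(X)$ extends to an $\mathcal O_{\C_q}$-point of $\cM$. Suppose that $\Phi_\fl$ is not a unit at this point. Then the special fiber carries a class in $\cH_\fl$. By regularity this class lifts to $\Xbar$, and the lift lies in $\cH_\fl$ because $\cH_\fl$ is open. Hence $\Phi_\fl(x)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Suppose that the theorem fails for some $d,e,s$. By Lemma~\ref{lem:beta}, there are surfaces satisfying its hypotheses whose period points $x_i\in S(\Lambda_1,3p)(K_i)$ have $[K_i:\Q]$ bounded and $\beta(x_i/K_i)\to\infty$. By Lemma~\ref{lem:MW}, $h(x_i)\to\infty$. We pass to subsequences freely.

We first remove the short Hodge classes. Choose primitive sublattices $N_i^0\subset N_{x_i}$ of bounded discriminant, with rank as large as possible along a subsequence. By maximality, the minimum of the orthogonal complement of $N_i^0$ in $N_{x_i}$ tends to infinity. An arithmetic group has finitely many orbits on such sublattices. So we may assume that the $x_i$ lie in one component and that $N_i^0$ is a fixed sublattice $N^0\subset\Lambda_1$. Its rank is less than $26$, since otherwise the $x_i$ would lie in a finite set.

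Put $\Lambda=(N^0)^\perp$. Up to a fixed change of level structure, which only permutes the lines $\fl$, the $x_i$ are the images of points $y_i$ on one geometric component $Y$ of $S(\Lambda,3p)$. The $y_i$ have bounded degree, $T_{y_i}=T_{x_i}$, and $\min N_{y_i}\to\infty$. Theorem~\ref{thm:local} gives
\begin{equation}\label{eq:small}
t_m(y_i)=o(h(y_i))\qquad\text{for every }m.
\end{equation}

We may assume that $\cL=\{\fl:\Phi_\fl(x_i)\ne0\}$ is independent of $i$, and that one form $f=f_j$ vanishes at none of the $x_i$. Let $\Psi$ be the restriction of $\prod_{\fl\in\cL}\Phi_\fl$ to $Y$. By \eqref{eq:p}, its weight is at least $6p^{26}$.

At a zero of $\Psi$, some $\Lambda_{1,\fl}$ with $\fl\in\cL$ has a Hodge root. This root does not lie in $N^0_\Q$, since $\Phi_\fl$ is not identically zero on $Y$. Its projection to $\Lambda_\Q$ is therefore a nonzero Hodge class of bounded square and denominator. So the zeros of $\Psi$ lie in $Z(m)$ for some $m$. By Proposition~\ref{prop:contraction}, Lemma~\ref{lem:discs} applies to $\Psi$, $f$ and $\eta$.

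Now compute $h^*(y_i)$ using $\Psi$. By Lemma~\ref{lem:unit}, only $s+O(1)$ values of $q$ contribute. At these we apply Lemma~\ref{lem:discs}. The resulting terms in $\lambda_f$ have weighted sum at most $k_0h^*(y_i)+O(1)$, because the sum of the omitted terms is bounded below. We obtain
\[
6p^{26}\,h^*(y_i)\le\eta k_0\,h^*(y_i)+\bigl(s+O(1)\bigr)\bigl(J\,t_m(y_i)+O(\log2h(y_i))\bigr).
\]
By \eqref{eq:p} and \eqref{eq:small}, the right side is at most $(p^{26}+o(1))h^*(y_i)$. This is a contradiction. \qed

\subsection{Proof of Theorem~\ref{thm:pencil}}
Let $\Lambda$ be the generic transcendental lattice. After replacing $C$ by a finite \'etale cover and enlarging $k$, we have a period morphism $C\to S(\Lambda)$. Its image lies in no divisor $Z(m)$, and the poles of $\varphi$ map into $Z(m)$ for some $m$. In particular the morphism is nonconstant.

Suppose that the bounds fail for points $c_i\in C(K_i)$, with images $x_i$. As in Lemma~\ref{lem:beta}, we may assume that $\beta(x_i/K_i)\to\infty$, and so $h(x_i)\to\infty$. Each $Z(B)$ has finite preimage in $C$, so $\min N_{x_i}\to\infty$.

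Write $h_{\mathrm W}$ for the Weil height of an algebraic number. We have $h(x_i)\ll h_{\mathrm W}(\varphi(c_i))+1$. Since $\varphi(c_i)$ is $s$-integral, there is a place $\iota$ with
\[
\log|\varphi(c_i)|_\iota\ge\frac{h_{\mathrm W}(\varphi(c_i))}{s+1}.
\]
Fix coordinate discs about the poles of $\varphi$ at all places, taking residue discs above almost all primes. On these discs $\omega$ has generators with $A=O(1)$. For large $i$, the point $\iota(c_i)$ lies in one of them, and its coordinate $a$ satisfies $-\log|a|\gg\log|\varphi(c_i)|_\iota$. Hence $t_m(x_i)\gg h(x_i)$, contradicting Theorem~\ref{thm:local}. \qed

\subsection{Proof of Corollary~\ref{cor:elliptic}}
Let $\mathcal E$ be the universal elliptic curve over $Y(3)$. Apply Theorem~\ref{thm:pencil}, with $\varphi=1/(j-j(E_0))$, to $\Kum(\mathcal E\times\mathcal E)$ in case (1) and to $\Kum(\mathcal E\times E_0)$ in case (2). In both cases the Picard rank jumps where $j=j(E_0)$, and $E$ is a fiber of $\mathcal E$ over an extension of bounded degree. By \cite{SZ12}, for $X=\Kum(E\times E')$ there is an isomorphism of Galois modules
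\[
\Br(\Xbar)[p]\simeq\Hom(E[p],E'[p])\big/\bigl(\Hom(\overline E,\overline{E'})\otimes\F_p\bigr).
\]
If (1) fails, then over an extension of degree at most $2$ the Galois action commutes with a nonscalar endomorphism of $E[p]$. If (2) fails, the given isomorphism is a nonzero invariant class. Either way $p$ divides the order of a group that Theorem~\ref{thm:pencil} bounds. \qed

\appendix
\section{Neighbors without Short Hodge Classes}

This appendix supplies the construction used in Theorem~\ref{thm:local}. Keep the notation $\Lambda\subset\Lambda_0=\Lambda_2\oplus\Z^\kappa$ of its proof, and let $o_1,\dots,o_\kappa$ be the standard basis of $\Z^\kappa$. Write $W=W_2\oplus\Z^\kappa$ for the orthogonal complement of $\Lambda$, and put $g=|\disc\Lambda|$. Then $g\Lambda_0\subset\Lambda\oplus W$. As $\Lambda_0$ is indefinite of odd rank, every unimodular lattice of the same signature is isometric to it.

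\begin{proposition}\label{prop:lattice}
For every $B$ there is $B'$ with the following property. Let $x\in S(\Lambda)(K)$, and suppose that $\Gal_K$ acts trivially on $N_x$, that $\min N_x>B'$, and that $\beta(x/K)>B'$. Then there is $n\le2\beta(x/K)$ such that, for every $r\in\Lambda_x$, some Galois-stable $n$-neighbor of $\Lambda_{0,x}$ contains $r$ or $r+o_1$ and has no nonzero Hodge class of square at most $B$.
\end{proposition}

We drop the subscript $x$, and let implied constants depend on $B$.

\subsection{The case $N\ne0$}
The Hodge lattice of $\Lambda_0$ is $N_0=N_2\oplus\Z^\kappa$, where $N_2$ contains $N\oplus W_2$ with bounded index. Galois acts trivially on it. Put $D=\disc N_2=|\disc T|$. If $B'$ is large, then $D$ is large, and every vector of $N_0$ of square at most $B$ lies in $W$. Take $n=p$ to be a prime with $D<p\le2D$. Then $N_0/p=N/p\oplus W/p$, and both summands are nondegenerate.

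If $r$ is orthogonal to $N/p$, put $r_0=r$. Otherwise put $r_0=r+o_1$. Let $V\subset N_0/p$ be the subspace orthogonal to $r_0$, and let $v$ be its dimension. In the first alternative $V=N_0/p$. In the second, $V$ is a hyperplane on which the $o_1$-coordinate is determined by the $N_2$-component. In both, $V$ projects onto $W/p$ and contains $o_2,\dots,o_\kappa$.

It follows that $V$ contains $\gg p^{v-2}$ isotropic lines $\fl$. For each of them, $\Lambda_{0,\fl}$ is Galois stable and contains $r_0$. By \eqref{eq:kneser}, it can contain a nonzero Hodge class of square at most $B$ in only two ways.

First, $\fl$ may be orthogonal to one of the $O(1)$ short nonzero vectors of $W$. Each such vector cuts out a proper subspace of $V$, because $V$ projects onto $W/p$. This excludes $O(p^{v-3})$ lines.

Second, $\fl$ may be generated by a vector $u\in N_0$ with $u^2=jp^2$, for an integer $1\le j\le B$. We count these vectors. The successive minima of $N_2$ are $O(\sqrt D)$, and their product is $\gg\sqrt D$. So there are $O(p^{\rk N_2}/\sqrt D)$ choices for the $N_2$-component. The $o_1$-coordinate has $O(p)$ possible values in the first alternative and $O(1)$ in the second. The remaining $\kappa-1\ge5$ coordinates have a prescribed sum of squares of size $O(p^2)$, which leaves $O(p^{\kappa-3})$ choices. In both alternatives the total is $O(p^{v-2}/\sqrt D)$.

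For large $D$, some line avoids both exclusions. \qed

\subsection{The case $N=0$}
Now $T=\Lambda$, and the exponent $E$ of $(\Lambda\otimes\Q/\Z)^{\Gal_K}$ is large. Choose $a\in\Lambda$ such that $a/E$ is invariant and has order $E$. Put $n=E$ if $E$ is odd, and $n=E/2$ otherwise.

Let $n_1$ be the order of $r.a$ in $\Z/n$. If $n_1\le\sqrt n$, put $n'=n/n_1$ and $r_0=r$; then $n'\mid r.a$. Otherwise put $n'=n$ and $r_0=r+o_1$. In both alternatives $n'\ge\sqrt n$. We construct an $n'$-neighbor, which is in particular an $n$-neighbor.

Order a basis $(b_j)$ of $W$ as follows: first $o_1,o_2$, then a basis of $W_2$, then $o_3,\dots,o_\kappa$. Let $R$ be a constant, to be chosen in terms of $B$. We claim that for large $n'$ there is $w=\sum c_jb_j\in W$ such that
\begin{enumerate}
\item $(a+w).r_0\equiv0\bmod n'$;
\item $c_2$ is prime to $n'$;
\item $\sum y_jc_j\not\equiv0\bmod n'$ for every nonzero integer vector $(y_j)$ with all $|y_j|\le R$;
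\item $(a+w)^2\equiv0\bmod n'^2$.
\end{enumerate}
In the first alternative (1) is automatic, and we take $c_1=1$. In the second we take $c_1=-r.a$. Either way $c_1$ has order greater than $R$ modulo $n'$. Choose the next coefficients one at a time, stopping before that of $o_3$. At each step (3) forbids $O(1)$ residues, so (2) can be arranged too.

To obtain (4), require the last $\kappa-2\ge5$ coefficients to have as sum of squares the appropriate integer in $[n'^2,2n'^2)$. A solution that violates (3) lies on one of $O(1)$ affine hyperplanes. Integer points on large spheres in at least five variables are equidistributed, so some solution avoids these hyperplanes. This proves the claim.

Put $u=a+w$ and
\[
\Lambda^u=\{y\in\Lambda_0:y.u\equiv0\bmod n'\},\qquad\Lambda'=\Lambda^u+\Z\,u/n' .
\]
By (2) and (4), $\Lambda'$ is integral, and $\Lambda^u=\Lambda'\cap\Lambda_0$ has index $n'$ in both $\Lambda_0$ and $\Lambda'$. So $\Lambda'$ is unimodular and is an $n'$-neighbor. By (1), it contains $r_0$.

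Let $\gamma\in\Gal_K$. Then $\gamma u=u+Ez$ with $z\in\Lambda\otimes\widehat\Z$, so $\gamma$ preserves $\Lambda^u\otimes\widehat\Z$. From $(\gamma u)^2=u^2$ we get $2u.z\equiv0\bmod E$. Either $n'$ is odd or $E/n'$ is even. In both cases $\gamma(u/n')-u/n'=(E/n')z$ lies in $\Lambda^u\otimes\widehat\Z$. Hence $\Lambda'$ is Galois stable.

Finally, let $y\in\Lambda^u+ju/n'$ be a Hodge class, so that $y\in W_\Q$. Projecting to $\Lambda_\Q$ gives $ja/n'\in\Lambda^\vee$, and so $n'\mid gj$. Thus $gy\in\Lambda^u\cap W$, that is,
\[
\sum_i (gy.b_i)\,c_i\equiv0\bmod n' .
\]
If $0<y^2\le B$, the integers $gy.b_i$ are not all zero and are bounded in terms of $B$. Taking $R$ to be this bound contradicts (3). \qed

\end{document}
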